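\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsthm,amssymb,enumerate,times}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Parabolic equations without pointwise ellipticity]{H\"older continuity of the gradient\\ for a class of parabolic equations\\ without pointwise ellipticity}
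\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded weak solutions to $u_t=\dv(g(|Du|)Du/|Du|)$ have H\"older continuous gradient, in every dimension, as soon as $g$ is quasisymmetric. Lieberman's bounds on $sg'(s)/g(s)$ are thus not needed, and the equation may be degenerate and singular at dense sets of values of $|Du|$. The proof combines a De Giorgi lemma for the gradient, a Liouville theorem and an anisotropic intrinsic geometry.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the regularity of the gradient of solutions to
\begin{equation}\label{eq}
u_t-\dv\A(Du)=0\quad\text{in }\Omega_T:=\Omega\times(0,T),\qquad \A(\xi):=\frac{g(|\xi|)}{|\xi|}\,\xi .
\end{equation}
Here $\Omega\subset\R^n$ is open, $n\ge2$, and $g:\R_+\to\R_+$ is continuous and strictly increasing, with $g(0)=0$. The theory of \eqref{eq} has been built on the condition of Lieberman \cite{Li1},
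\begin{equation}\label{lieb}
0<g_0-1\le\frac{sg'(s)}{g(s)}\le g_1-1<\infty\qquad\text{for all }s>0,
\end{equation}
whose prototype is the $p$-Laplacian, $g(s)=s^{p-1}$. For the prototype, the H\"older continuity of $Du$ is due to DiBenedetto and Friedman \cite{DF}. Under \eqref{lieb}, Baroni and Lindfors \cite{BL} proved Lipschitz estimates in the supercritical range. They also pointed to the interaction of degenerate and singular behaviour as the main thing to be understood. H\"older estimates for $Du$, also for systems, are in \cite{Li2,DSS,OSS} under a continuity assumption on $g'$. The most complete scalar result is that of Antonini \cite{An}, which covers bounded solutions for all $g_0,g_1$ and allows non-radial vector fields and coefficients.

The eigenvalues of $D\A(\xi)$ are $g'(|\xi|)$ and $g(|\xi|)/|\xi|$, and \eqref{lieb} says that they are comparable. Thus the equation is uniformly parabolic wherever $|Du|$ is comparable to a constant, and the classical linear theory applies there. All the results above depend on this. We shall assume only that $g$ is \emph{quasisymmetric} in the sense of Beurling and Ahlfors \cite{BA}: for some $K\ge1$,
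\begin{equation}\label{qs}
\frac1K\le\frac{g(s+h)-g(s)}{g(s)-g(s-h)}\le K\qquad\text{whenever }0<h\le s.
\end{equation}
This condition follows from \eqref{lieb} and has the same scale invariance, but it gives no pointwise control of $g'$. It allows $g'=0$ almost everywhere and $g'=\infty$ on a dense set, in which case \eqref{eq} is uniformly parabolic on no open set of gradients. A loss of ellipticity at a nonzero gradient occurs already in the gas flows that motivate \cite{BL}, where \eqref{lieb} fails exactly when the flow becomes sonic.

Degeneracy away from the origin is delicate even for stationary solutions; see the survey \cite{Mo2}. In the plane there are results of De Silva and Savin \cite{DS} and, more recently, \cite{LL,La,LT}. In higher dimensions Colombo and Figalli \cite{CF} proved that the gradient is continuous outside a convex set containing the degeneracies; see \cite{St} for a parabolic version. For \eqref{eq} these results say nothing inside the largest degenerate sphere. Moreover, Mooney \cite{Mo1} constructed a strictly convex functional in $\R^4$ with a Lipschitz minimizer that is not $C^1$, so that some structure is needed.

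Our main result is the following. We write
\[
Q_r^\lambda(x_0,t_0):=B_r(x_0)\times\big(t_0-r^2\lambda/g(\lambda),t_0\big).
\]

\begin{Theorem}\label{main}
Let $g$ satisfy \eqref{qs} and let $u$ be a locally bounded weak solution to \eqref{eq}. Then $Du$ is locally H\"older continuous. More precisely, there are $\alpha\in(0,1)$ and $c\ge1$, depending only on $n$ and $K$, with the following property. If the closure of $Q_r^\lambda$ lies in $\Omega_T$ and $\osc_{Q_r^\lambda}u\le\lambda r$, then
\begin{equation}\label{mainest}
\sup_{Q^\lambda_{r/2}}|Du|\le c\lambda\qquad\text{and}\qquad
\osc_{Q^\lambda_\rho}Du\le c\lambda\Big(\frac\rho r\Big)^\alpha\quad\text{for }0<\rho\le\frac r2 .
\end{equation}
\end{Theorem}

For mere continuity much less is needed. Set $\omega_M(\delta):=\min_{0\le s\le M}\big(g(s+\delta)-g(s)\big)$ and consider the condition
\begin{equation}\label{loglog}
\int_0^1\log\log\Big(3+\frac1{\omega_M(\delta)}\Big)\,d\delta<\infty\qquad\text{for every }M\ge1 .
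\end{equation}
It allows increments as small as $\exp(-\exp\delta^{-1/2})$ and puts no upper bound on them.

\begin{Theorem}\label{cont}
Let $g$ satisfy \eqref{loglog}. If $u$ is a weak solution to \eqref{eq} with locally bounded gradient, then $Du$ is continuous. Every solution in $\R^n\times(-\infty,0)$ with bounded gradient is an affine function of $x$ alone.
\end{Theorem}

\begin{Remark}
The function $u(x,t)=nt+\int_0^{|x|}g^{-1}$ solves \eqref{eq}, and $|Du|=g^{-1}(|x|)$. Hence $Du$ cannot in general be more regular than $g^{-1}$. In particular $\alpha$ must depend on $K$, and H\"older continuity is false under \eqref{loglog} alone. Our exponent comes from a compactness argument and is not explicit. We do not claim that \eqref{loglog} is necessary. The proofs use both that $u$ is scalar and that $\A$ is exactly radial.
\end{Remark}

\subsection{Main ideas and technical tools}
There are three ingredients.

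The first is a De Giorgi lemma, Proposition \ref{dg}: if a directional derivative is below a level on most of a cylinder, it is almost below that level on the half cylinder. We do not differentiate the equation. We compare $u$ with an infimum of its translates, a one-sided form of the Lipschitz truncation of \cite{AF}. In the plane, a related stability property of convex constraints on the gradient is proved in \cite{LT}.

The second is a Liouville theorem, Theorem \ref{liou}. Ancient solutions are stationary by a Bernstein-type bound for $u_t$; compare \cite{LLYZ} for the $p$-Laplacian. For stationary solutions the usual tool, the strong maximum principle for the gradient, is not available. However, rotations and dilations generate exact solutions of the linearized equation. With their help we show that an extremal value of the gradient either propagates to infinity in one direction, or is attained on every line with that direction. Both cases lead to a solution lying on one side of an affine function, and then to one that is affine in a half-space. We classify the latter by barriers.

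The third is an intrinsic geometry. Near a nonzero gradient the diffusion along $Du$ may be much faster or much slower than across it, so the cylinders must be stretched in space as well as in time. Condition \eqref{qs} makes the rescaled equations a compact family. This is modelled on Caffarelli's normalization of sections for doubling Monge--Amp\`ere measures \cite{Ca}. Anisotropic blow-up was used for the infinity Laplacian by Evans and Savin \cite{ES}, and is combined with a Liouville theorem for that operator in \cite{OAI}.

\section{Preliminary material: notation, the function $g$, scaling}

\subsection{Notation}
The letter $c$ denotes a constant, at least one, that may change from line to line. We write $x=(x',x_n)$ and $e:=(0,\dots,0,1)$. Primes, as in $B_r'$, $D'$ and $\Delta'$, refer to $\R^{n-1}$, and lines parallel to $e$ are called vertical. We set $Q_r:=B_r\times(-r^2,0)$. Subscripts on solutions denote partial derivatives, except for the sequence indices $j,k,l$. Suprema and oscillations of gradients are essential ones.

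For a Lipschitz function $u$ of $x$ we let $\D u(x)$ be the set of all $\xi$ such that
\[
|\{|Du-\xi|<\delta\}\cap B_\delta(x)|>0\qquad\text{for every }\delta>0 .
\]
This set is compact and nonempty, and $\D u$ has closed graph. If $V$ is a neighbourhood of $\D u(x)$, then $Du\in V$ almost everywhere near $x$. In particular $u$ is differentiable at $x$ if $\D u(x)$ is a single point.

\subsection{Properties of $g$}
Under \eqref{qs}, each half of an interval carries a fraction between $1/(1+K)$ and $K/(1+K)$ of the increment of $g$. By repeated bisection there are $c,q\ge1$, depending on $K$, such that
\begin{equation}\label{doubling}
\frac1c\Big(\frac{|J|}{|I|}\Big)^q\le\frac{|g(J)|}{|g(I)|}\le c\Big(\frac{|J|}{|I|}\Big)^{1/q}\qquad\text{for all intervals }J\subset I\subset\R_+ .
\end{equation}
Hence \eqref{qs} implies \eqref{loglog}. The primitive $G(s):=\int_0^sg$ and its Young conjugate $G^*$ are both doubling. The functions satisfying \eqref{qs} with $g(1)=1$ form a compact family under locally uniform convergence.

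For any $g$, with $s=|\xi|$ and $r=|\zeta|$, we have
\begin{equation}\label{identity}
\langle\A(\xi)-\A(\zeta),\xi-\zeta\rangle=(g(s)-g(r))(s-r)+\Big(\frac{g(s)}s+\frac{g(r)}r\Big)(sr-\xi\cdot\zeta).
\end{equation}
If $0<\delta\le1$, $|\xi|,|\zeta|\le M$ and $|\xi-\zeta|\ge\delta$, it follows that
\begin{equation}\label{mono}
\langle\A(\xi)-\A(\zeta),\xi-\zeta\rangle\ge\tfrac14\,\omega_M(\delta/2)\,|\xi-\zeta|^2 .
\end{equation}
Indeed, the mean slope of $g$ on a subinterval of $[0,M]$ of length at least $\delta/2$ is at least $\omega_M(\delta/2)$. Moreover $\max\{s,r\}\ge\delta/2$, and either $|s-r|\ge|\xi-\zeta|/2$ or $sr-\xi\cdot\zeta\ge|\xi-\zeta|^2/4$.

\subsection{Some concrete examples}
Condition \eqref{lieb} implies \eqref{qs}. If $h\le s/2$, then $g'$ is comparable to $g(s)/s$ on $[s-h,s+h]$; otherwise both increments are comparable to $g(s)$.

The functions with $g'(s)=|s-1|^\beta$ or $g'(s)=|\sin s|^\beta$, where $\beta>-1$ and $\beta\neq0$, satisfy \eqref{qs} but not \eqref{lieb}. The same is true of the mass flux of a polytropic gas, whose derivative vanishes linearly at the sonic speed $s_*$, if it is continued by $g(s_*)+(s-s_*)^2$. Finally, there are purely singular quasisymmetric functions \cite{BA}. For these, $g'=0$ almost everywhere and $g'=\infty$ on a dense set.

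\subsection{Solutions and their basic properties}

\begin{Definition}
A locally bounded function $u$ is a \emph{weak solution} to \eqref{eq} if it has a weak spatial gradient with $G(|Du|)\in L^1_{\rm loc}$ and \eqref{eq} holds in the sense of distributions.
\end{Definition}

Rescaling will produce vector fields that are not radial, so we need a second notion.

\begin{Definition}
Let $M,L\ge1$, and let $\varpi:(0,1]\to(0,1]$ be nondecreasing with $\int_0^1\log\log(3+1/\varpi)<\infty$. A continuous field $\B:\overline B_M\to\R^n$ is \emph{of class} $(M,L,\varpi)$ if $|\B|\le L$ and
\[
\langle\B(\xi)-\B(\zeta),\xi-\zeta\rangle\ge\varpi(\delta)\qquad\text{whenever }|\xi-\zeta|\ge\delta .
\]
A \emph{Lipschitz solution} for $\B$ is a distributional solution of $u_t=\dv\B(Du)$ with bounded spatial gradient. When a class is specified, we require $|Du|\le M$.
\end{Definition}

By \eqref{mono}, under \eqref{loglog} the field $\A$ belongs to such a class for every $M$. The scaling $u\mapsto u(rx,r^2t)/r$ preserves Lipschitz solutions.

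\begin{Lemma}\label{basic}
Let $\B$ and $\B_j$ be of class $(M,L,\varpi)$.
\begin{enumerate}[\rm(a)]
\item A Lipschitz solution in $Q_1$ satisfies $|u(x,t)-u(x,s)|\le c(n,M,L)|t-s|^{1/2}$ for $x\in B_{7/8}$.
\item Let $\B_j\to\B$ uniformly, and let $u_j$ be Lipschitz solutions for $\B_j$ in $Q_R$ with $u_j(0,0)=0$. Then a subsequence converges to a Lipschitz solution for $\B$. On each $Q_r$ with $r<R$ the convergence is uniform, and the gradients converge in measure.
\item The minimum of finitely many Lipschitz solutions is a supersolution.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (a), test with a spatial mollifier of radius $|t-s|^{1/2}/8$.

In (b), uniform convergence of a subsequence follows from (a). Test the difference of two equations with $(u_j-u_l)\eta$, where $\eta$ is a cutoff. This gives $\iint\langle\B(Du_j)-\B(Du_l),Du_j-Du_l\rangle\eta\to0$, so the gradients are Cauchy in measure.

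For (c), let $m_\eps:=-\eps\log\sum_j\exp(-u_j/\eps)$, $p_j:=\exp((m_\eps-u_j)/\eps)$ and $\sigma_j:=\B(Du_j)$. The chain rule, justified by mollification, gives
\[
\partial_tm_\eps-\dv\sum_jp_j\sigma_j=\frac1{2\eps}\sum_{j,l}p_jp_l\langle\sigma_j-\sigma_l,Du_j-Du_l\rangle\ge0 .
\]
Now let $\eps\to0$, recalling that $Du_j=Du_l$ almost everywhere on $\{u_j=u_l\}$.
\end{proof}

\subsection{The intrinsic geometry}\label{geometry}
Assume \eqref{qs}. Given $\xi\in\R^n$ and $h>0$, set $s=|\xi|$, $\nu=\xi/s$ and
\begin{gather*}
\Gamma:=g(s+h)-g(s),\qquad \Theta:=\Big(h\Gamma\,\frac{s+h}{g(s+h)}\Big)^{1/2},\qquad \Lambda:=\Theta(I-\nu\otimes\nu)+h\,\nu\otimes\nu,\\
\B_{\xi,h}(\zeta):=\frac1{h\Gamma}\,\Lambda\big[\A(\xi+\Lambda\zeta)-\A(\xi)\big],\qquad|\zeta|\le1 .
\end{gather*}
For $\xi=0$ we have $\Theta=h$ and $\Lambda=hI$. If $r>0$ and
\begin{equation}\label{change}
u(x,t)=\xi\cdot x+r\,w\big(\Lambda x/r,\,h\Gamma t/r^2\big),
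\end{equation}
then $Du=\xi+\Lambda Dw$, and $u$ solves \eqref{eq} if and only if $w_t=\dv\B_{\xi,h}(Dw)$.

\begin{Lemma}\label{family}
Consider all fields $\B_{\xi,h}$, as $\xi$, $h$ and $g$ vary with $K$ fixed.
\begin{enumerate}[\rm(a)]
\item They belong to one class $(1,L,\varpi)$, depending only on $n$ and $K$.
\item Up to rotations, every sequence of them has a uniformly convergent subsequence. The limit is either a field of the same form or a field $(\zeta',\gamma(\zeta_n))$, where $\gamma$ is continuous and $\gamma(\tau)-\gamma(\tau')\ge(\tau-\tau')^q/c$ for $\tau>\tau'$.
\item Let $\xi_1\in\xi+\Lambda\overline B_1$ and $h_1=h/2$, and let $\Gamma_1,\Lambda_1$ correspond to $(\xi_1,h_1)$. Then $\|\Lambda_1^{-1}\Lambda\|\le c_1$ and $h\Gamma\le c_1^2h_1\Gamma_1$, with $c_1=c_1(n,K)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The statements are unchanged if $g,\xi,h$ are replaced by $g(\lambda\,\cdot)/g(\lambda)$, $\xi/\lambda$, $h/\lambda$. After a rotation we may therefore assume $\xi=(1-h)e$, $0<h\le1$ and $g(1)=1$. Then $\Theta^2=h\Gamma$ and $h^q/c\le\Gamma\le\min\{1,ch^{1/q}\}$.

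If $h$ stays away from zero, then $\Lambda^{\pm1}$, $\Lambda_1^{-1}$, $1/\Gamma$ and $1/\Gamma_1$ stay bounded. All the claims then follow from \eqref{doubling}, \eqref{mono} and the compactness of the normalized functions $g$.

Let now $h\le1/4$. For $|\zeta|\le1$ put $\eta:=\xi+\Lambda\zeta=(\Theta\zeta',1-h+h\zeta_n)$, $r:=|\eta|$ and $\nu:=\eta/r$. Then
\[
0\le r-\eta_n\le\Theta^2,\qquad 1-2h\le r\le1+h,\qquad|\nu-e|\le c\Theta .
\]
By \eqref{doubling}, the functions $\gamma_h(\tau):=(g(1-h+h\tau)-g(1-h))/\Gamma$ satisfy
\[
(\tau-\tau')^q/c\le\gamma_h(\tau)-\gamma_h(\tau')\le c(\tau-\tau')^{1/q}\qquad\text{for }-2\le\tau'<\tau\le2 .
\]
Moreover
\[
\B_{\xi,h}(\zeta)=\Big(\frac{g(r)}r\,\zeta',\ \gamma_h\big(\zeta_n+O(\Gamma)\big)+O(h)\Big).
\]
This gives the uniform bound in (a), and it gives (b) when $h\to0$.

For a second point $\tilde\zeta$, identity \eqref{identity} yields
\[
c\,\langle\B_{\xi,h}(\zeta)-\B_{\xi,h}(\tilde\zeta),\zeta-\tilde\zeta\rangle\ge\Big(\frac{|r-\tilde r|}h\Big)^{q+1}+\frac{|\nu-\tilde\nu|^2}{\Theta^2}.
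\]
Since $|\nu_n-\tilde\nu_n|\le c\Theta|\nu-\tilde\nu|$ and $\Theta^2\le h$, we also have $|\zeta-\tilde\zeta|\le c|r-\tilde r|/h+c|\nu-\tilde\nu|/\Theta$. Thus (a) holds with $\varpi$ of power type.

Finally, taking $\eta=\xi_1$ we find $\Gamma_1\ge\Gamma/c$, $\Theta_1\ge\Theta/c$ and $|\nu_1-e|\le c\Theta$. Multiplying out,
\[
\|\Lambda_1^{-1}\Lambda\|\le c\Big(1+\Big(\frac h\Theta+\frac\Theta h\Big)|\nu_1-e|\Big)\le c .\qedhere
\]
\end{proof}

\section{A priori gradient estimates}

In this section we consider Lipschitz solutions, and no symmetry of the vector field is used.

\begin{Proposition}\label{dg}
For every $\delta\in(0,1]$ there is $\mu=\mu(n,M,L,\varpi,\delta)>0$ with the following property. Let $u$ be a Lipschitz solution in $Q_1$ for a field $\B$ of class $(M,L,\varpi)$, let $b$ be a unit vector, and let $k\in\R$. If
\[
|\{D_bu>k\}\cap Q_1|\le\mu,
\]
then $D_bu\le k+\delta$ almost everywhere in $Q_{1/2}$.
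\end{Proposition}

\begin{proof}
We may assume $|k|\le M$. Let $\kappa:=1+1/(n+2)$. We first choose numbers $\delta_j$, $j\ge0$, with
\begin{equation}\label{deltas}
\delta_j\ge2^{-j-3}\delta,\qquad\sum_j2\delta_j\le\delta,\qquad\sum_j\kappa^{-j}\log\frac1{\varpi(\delta_j/2)}<\infty .
\end{equation}
To do so, let $\eps_j$ be the measure of the set where the nonincreasing integrable function $\log\log(3+1/\varpi)$ exceeds $N+j\log\sqrt\kappa$. Then $\sum\eps_j\le\delta/8$ for $N$ large, and $\delta_j:=2\eps_j+2^{-j-3}\delta$ satisfies \eqref{deltas}.

For a level $\ell$ define on $Q_{3/4}$ the nonnegative function
\[
z_\ell(x,t):=\max_{0\le\tau\le1/8}\big(u(x,t)-u(x-\tau b,t)-\ell\tau\big).
\]
Set $k_0:=k$, $k_{j+1}:=k_j+2\delta_j$, $r_j:=\frac12+2^{-j-2}$ and
\[
Y_j:=|\{D_bu>k_j\}\cap Q_{r_j}|,\qquad d_j:=\sup_{Q_{r_j}}z_{k_j}.
\]
For each $\tau$, the positive part of $u(x,t)-u(x-\tau b,t)-k\tau$ has integral at most $2M\mu$ over $Q_{3/4}$. These functions are equicontinuous by Lemma \ref{basic}(a). Hence both $Y_0$ and $d_0$ are as small as we wish if $\mu$ is small.

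Suppose that, for some $j$,
\begin{equation}\label{induct}
d_j\le2^{-j-5}\delta_j .
\end{equation}
Put $\ell:=k_j+\delta_j$, $z:=z_\ell$, $r':=r_j-2^{-j-5}$ and $r'':=r_j-2^{-j-4}$. In $Q_{r_j}$ the expression defining $z$ is at most $d_j-\delta_j\tau$. So the maximum is attained only at values $\tau\le2^{-j-5}$. This has two consequences.

First, if $z>0$ at a point of $Q_{r'}$, then $(D_bu-k_j)_+$ has mean value larger than $\delta_j$ on a segment in $Q_{r_j}$ that is parallel to $b$ and ends at that point. The weak $(1,1)$ maximal inequality on almost every such line gives
\begin{equation}\label{support}
|\{z>0\}\cap Q_{r'}|\le cY_j/\delta_j .
\end{equation}
Second, if $\tau$ is optimal at $x$, then $\tau+h$ is a competitor at $x+hb$ for small $h>0$. Thus $D_b(u-z)\le\ell$, and
\begin{equation}\label{slope}
D_bz\ge\delta_j\qquad\text{almost everywhere in }E:=\{D_bu>k_{j+1}\}\cap Q_{r_{j+1}} .
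\end{equation}

Let $z^N$ be the maximum over the first $N$ terms of a dense sequence of values $\tau$ that starts with $0$. Then $0\le z^N\le z$, and $z^N\to z$ uniformly. By Lemma \ref{basic}(c) the function $u-z^N$ is a supersolution, so
\[
\partial_tz^N\le\dv\big(\B(Du)-\B(Du-Dz^N)\big).
\]
We test, after mollification, with $z^N\eta$, where $\eta$ is a standard cutoff between $Q_{r''}$ and $Q_{r'}$. By \eqref{support},
\begin{equation}\label{energy}
\sup_{-(r'')^2<t<0}\int_{B_{r''}}(z^N)^2\,dx+\varpi(\delta_j/2)\,\big|\{|Dz^N|\ge\delta_j/2\}\cap Q_{r''}\big|\le c\,2^j\,\frac{d_jY_j}{\delta_j}.
\end{equation}
Since $Dz^N\rightharpoonup Dz$ weakly, \eqref{slope} gives
\[
\delta_j|E|\le\lim_{N\to\infty}\iint_ED_bz^N\le\frac{\delta_j}2|E|+2M\liminf_{N\to\infty}\big|\{|Dz^N|\ge\delta_j/2\}\cap E\big| .
\]
Also, $z\ge z_{k_{j+1}}$ is $2M$-Lipschitz in $x$, and $d_{j+1}\le d_j\le r''-r_{j+1}$. Hence in the limit the first term of \eqref{energy} is at least $d_{j+1}^{n+2}/c$. For $Z_j:=Y_j+d_j^{n+2}$ we conclude that
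\[
Z_{j+1}\le C_jZ_j^\kappa,\qquad C_j:=\frac{c\,2^j}{\delta_j^2\,\varpi(\delta_j/2)} .
\]
By \eqref{deltas}, $S:=\sum_j\kappa^{-j}\log C_j$ is finite. As long as \eqref{induct} holds at the earlier steps, we get $\log Z_j\le\kappa^j(\log Z_0+S)$. If $\mu$ is small, this bound in turn implies \eqref{induct} at step $j$. By induction it holds for all $j$, and $Y_j\to0$.
\end{proof}

Applying the proposition to a countable dense set of directions, we obtain the following stability property.

\begin{Corollary}\label{stab}
Let $u_j$ be Lipschitz solutions in $Q_r$ for fields in a fixed class, and suppose that $Du_j\to Du$ in measure. If $Du$ takes values in a closed convex set $V$, then $\sup_{Q_{r/2}}\dist(Du_j,V)\to0$.
\end{Corollary}

The next proof follows the scheme of the Lipschitz estimate in \cite{BL}: a conditional bound on intrinsic cylinders is followed by an iteration over radii.

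\begin{Corollary}\label{lip}
Let $\B:\R^n\to\R^n$. Suppose that for each $\lambda\ge1$ there is $m(\lambda)\ge1$ such that $\B(\lambda\,\cdot)/m(\lambda)$ is of class $(4,L,\varpi)$. If $u$ is a Lipschitz solution for $\B$ in $Q_{3/4}$ with $\osc u\le N$, then $|Du|\le c(n,L,\varpi,N)$ in $Q_{1/2}$.
\end{Corollary}

\begin{proof}
Let first $v$ be a Lipschitz solution in $Q_1$ for a field of class $(4,L,\varpi)$, with $\osc v\le\eps\le1$. Testing with $(v-\inf v)\eta$ gives $|\{|Dv|>1\}\cap Q_{1/2}|\le c\eps$. We fix $\eps$ so small that Proposition \ref{dg} yields $|Dv|\le2$ in $Q_{1/4}$.

We apply this to
\[
v(x,t):=\frac1{\lambda\rho}\,u\Big(x_0+\rho x,\,t_0+\frac{\rho^2\lambda}{m(\lambda)}t\Big),\qquad\rho:=\frac N{\eps\lambda}.
\]
The corresponding cylinder has radius and depth at most $c_*/\lambda$, where $c_*:=(1+N/\eps)^2$. With $S(r):=\sup_{Q_r}|Du|$ it follows that
\[
S(r+c_*/\lambda)\le4\lambda\quad\Longrightarrow\quad S(r)\le2\lambda,\qquad\text{if }\tfrac12\le r\le\tfrac34-c_*/\lambda .
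\]
If $S(1/2)>16c_*$, using this with $\lambda=2^{j+3}c_*$ for $j=0,1,\dots$ would give $S(3/4)=\infty$.
\end{proof}

\section{Approximation}

\subsection{The gradient bound for weak solutions}

\begin{Proposition}\label{gradbound}
Assume \eqref{qs} and $g(1)=1$. Let $u$ be a weak solution in a neighbourhood of $\overline Q_1$ with $\osc_{Q_1}u\le1$. Then $|Du|\le c(n,K)$ in $Q_{1/2}$.
\end{Proposition}

\begin{proof}
For $k\ge2$ let $g_k(s):=k\int_1^{1+1/k}g(\lambda s)\,d\lambda$ on $[1/k,k]$. Extend $g_k$ continuously by multiples of $s$ on $[0,1/k]$ and $[k,\infty)$. The corresponding radial field $\A_k$ is Lipschitz and strongly monotone, and $g_k\to g$ locally uniformly. With $c=c(K)$ we have
\[
g_k(2s)\le c\,g_k(s),\qquad g_k(s+h)-g_k(s)\ge\frac1c\Big(\frac h{s+h}\Big)^qg_k(s+h).
\]
Indeed, these inequalities hold for $g$ by \eqref{doubling}, hence for its averages, and they hold for linear functions. They survive the gluing, since the upper half of $[s,s+h]$ contains an interval of length $h/6$ that lies in one of the three pieces. Consequently $G_k$ and $G_k^*$ are doubling uniformly in $k$, and Corollary \ref{lip} applies to $\A_k$ with $m(\lambda)=g_k(\lambda)$, again uniformly in $k$.

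Let $u^\eps$ and $\sigma^\eps$ be space-time mollifications of $u$ and $\A(Du)$ that use only past times. On $Q:=Q_{7/8}$ we have $\partial_tu^\eps=\dv\sigma^\eps$ and $\osc u^\eps\le1$. Both $\sigma^\eps$ and $\A(Du^\eps)$ tend to $\A(Du)$ in $L^{G^*}(Q)$. We may thus choose $k=k(\eps)\to\infty$ so that
\[
\iint_QG_k(|Du^\eps|)\ \text{ is bounded},\qquad\iint_QG_k^*\big(|\sigma^\eps-\A_k(Du^\eps)|\big)\to0 .
\]
Let $v^\eps$ solve $v_t=\dv\A_k(Dv)$ in $Q$, with $v^\eps=u^\eps$ on the parabolic boundary. Then $\osc v^\eps\le1$ by the maximum principle. The difference quotients of $v^\eps$ solve uniformly parabolic linear equations, so $Dv^\eps$ is bounded in $Q_{3/4}$; see \cite{LSU}. By Corollary \ref{lip}, $|Dv^\eps|\le c(n,K)$ in $Q_{1/2}$.

Testing with $v^\eps-u^\eps$ and using Young's inequality, we get for each $\delta>0$
\[
I:=\iint_Q\langle\A_k(Dv^\eps)-\A_k(Du^\eps),Dv^\eps-Du^\eps\rangle\le\delta\iint_QG_k(|Dv^\eps-Du^\eps|)+c_\delta\,o(1).
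\]
The integrand on the left is at least $G_k(|Dv^\eps-Du^\eps|)/c-cG_k(|Du^\eps|)$. Hence the integral on the right is bounded, and $I\to0$. By \eqref{mono}, $Dv^\eps\to Du$ in measure on $Q_{1/2}$, and the bound passes to the limit.
\end{proof}

\subsection{Ancient solutions are stationary}\label{types}
Until the end of Section \ref{rigidity}, the symbol $\A$ denotes a field of one of the two types that arise in Lemma \ref{family}:
\begin{enumerate}
\item[(I)] the \emph{isotropic} field in \eqref{eq}, with $g$ satisfying \eqref{loglog};
\item[(S)] a \emph{split} field $\A(\xi)=(\xi',g(\xi_n))$, where $g:\R\to\R$ is continuous, strictly increasing, and satisfies \eqref{loglog} with the minimum taken over $|s|\le M$.
\end{enumerate}
To treat them together we set
\[
s=|\xi|,\quad\nu=\xi/s,\quad a=g(s)/s\quad\text{in case (I)},\qquad s=\xi_n,\quad\nu=e,\quad a=1\quad\text{in case (S)},
\]
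and $\Pi:=I-\nu\otimes\nu$. For smooth $g$ we have in both cases
\begin{equation}\label{DA}
D\A(\xi)=a\,\Pi+g'(s)\,\nu\otimes\nu .
\end{equation}

We use the following regularization. Given a bound $M\ge1$ for the gradients involved, extend $g$ oddly in case (I), and continue it affinely with slope one outside $[-M-1,M+1]$. Let $g_k(s):=(\phi_{1/k}*g)(s)+s/k$, where $\phi$ is an even mollifier. The resulting fields $\A_k=DF_k$ are smooth and uniformly elliptic, and they converge to $\A$ uniformly on $\overline B_{M+1}$. Mollification does not decrease $\inf_{s\in\R}(g(s+\delta)-g(s))$. Arguing as for \eqref{mono}, we therefore find $c$ and $\varpi$, independent of $k$ and with $\varpi$ as in Definition 2, such that on all of $\R^n$
\begin{equation}\label{global}
|\A_k(\xi)|\le c(1+|\xi|),\qquad\langle\A_k(\xi)-\A_k(\zeta),\xi-\zeta\rangle\ge\varpi(\delta)|\xi-\zeta|^2\quad\text{if }|\xi-\zeta|\ge\delta .
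\end{equation}

\begin{Lemma}\label{stationary}
A Lipschitz solution for $\A$ in $\R^n\times(-\infty,0)$ is independent of $t$.
\end{Lemma}

\begin{proof}
Let $|Du|\le M$ and fix $t_0<0$. Choose smooth, compactly supported, $M$-Lipschitz functions converging locally uniformly to $u(\cdot,t_0)$. Let $v=v_k$ solve the Cauchy problem for $\A_k$ with these data at time $t_0$. By \cite{LSU}, $v$ is smooth with bounded derivatives, and $|Dv|\le M$.

With $\LL:=\dv(D\A_k(Dv)D\,\cdot)$ we have $(\partial_t-\LL)v_t=0$ and
\[
(\partial_t-\LL)F_k(Dv)=-\tr\big[(D\A_k(Dv)D^2v)^2\big]\le-v_t^2/n .
\]
Hence, for every $N>0$, the functions
\[
\pm(t-t_0)v_t+NF_k(Dv)-\frac{n(t-t_0)}{4N}
\]
are subsolutions for $\partial_t-\LL$. Applying the maximum principle and then optimizing in $N$, we obtain $|v_t|\le c(t-t_0)^{-1/2}$, with $c$ independent of $k$ and $t_0$.

By Lemma \ref{basic}, a subsequence of $v_k$ converges to a Lipschitz solution $\bar v$ for $\A$, and $\bar v=u$ at $t=t_0$. Let $\eta$ be a cutoff between $B_R$ and $B_{2R}$. We test the difference of the two equations with $(u-\bar v)^{2n-1}\eta^{2n}$. Monotonicity, the boundedness of the fluxes and H\"older's inequality give
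\[
\sup_{t_0<t<0}\|\eta(u-\bar v)(\cdot,t)\|_{L^{2n}}\le c|t_0|\,\|D\eta\|_{L^{2n}}\le c|t_0|R^{-1/2}.
\]
Thus $u=\bar v$, and $|u_t|\le c(t-t_0)^{-1/2}$. It remains to let $t_0\to-\infty$.
\end{proof}

\subsection{Second order estimates for stationary solutions}
By an \emph{entire solution} we mean a Lipschitz function on $\R^n$ with $\dv\A(Du)=0$.

\begin{Lemma}\label{second}
Let $u$ be an entire solution and let $B$ be a ball.
\begin{enumerate}[\rm(a)]
\item There are smooth solutions $u_k$ of $\dv\A_k(Du_k)=0$ in $2B$, with uniformly bounded gradients, such that $u_k\to u$ uniformly and $Du_k\to Du$ in measure.
\item There is $H\in L^2(B)$ with the following property. Let $\Xi\in C_c^\infty(\R^n;\R^n)$ satisfy $\Xi(\xi)\cdot\nu(\xi)=0$, and in case (I) let $0\notin\spt\Xi$. Then
\[
|\dv\Xi(Du)|\le c\,\|D\Xi\|_\infty\,H\,\chi_{\{Du\in\spt\Xi\}}\qquad\text{in }B .
\]
The constant depends on $\Xi$ only in case (I), through a lower bound for $\dist(0,\spt\Xi)$.
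\item The set $\D u(x)$ is a single point for $\HH^{n-2}$-almost every $x$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Solve the Dirichlet problem for $\A_k$ in $3B$ with datum $u$. Testing with $u_k-u$ and using \eqref{global} gives $u_k\to u$ in $W^{1,2}$. The oscillations of $u_k$ are bounded by the maximum principle. By \eqref{global}, Corollary \ref{lip} applies with $m(\lambda)=\lambda$ and bounds the gradients in $2B$.

(b) We write $v=u_k$ and $\sigma=\A_k(Dv)$, and drop the index $k$ from $g$, $G$ and $a$. In case (I) the set $\{Dv=0\}$ can be ignored, since $D^2v=0$ almost everywhere on it. Let $H_k:=\sqrt a\,|\Pi D^2v|$. The field $J:=\sum_iv_i\,\partial_i\sigma$ satisfies
\begin{equation}\label{Q}
\dv J=\mathcal Q:=\sum_i\langle D\A_k(Dv)Dv_i,Dv_i\rangle\ge H_k^2 .
\end{equation}
In case (I) we have $s\dv(\nu\otimes\nu)=\nu\tr(\Pi D^2v)+\Pi D^2v\,\nu$ and
\[
J=\dv\big((sg-G)\,\nu\otimes\nu\big)-\sigma\tr(\Pi D^2v)+G\dv(\nu\otimes\nu).
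\]
In case (S) we have $|J'|\le cH_k$ and
\[
J_n=\dv'\big(g(v_n)D'v\big)+\partial_n\int_0^{v_n}\tau g'(\tau)\,d\tau-g(v_n)\Delta'v .
\]
In both cases $J$ is the divergence of a uniformly bounded matrix field, plus a term bounded by $cH_k$. Multiplying \eqref{Q} by $\eta^2$ and integrating by parts, we see that $H_k$ is bounded in $L^2(B)$. Let $H$ be the weak limit of a subsequence.

The function $\nu$ is constant in its own direction, so $\Xi\cdot\nu=0$ implies $\langle D\Xi\,\nu,\nu\rangle=0$. Thus the entry $v_{\nu\nu}:=\langle D^2v\,\nu,\nu\rangle$ does not appear in $\dv\Xi(Dv)=\tr(D\Xi\,D^2v)$. The inequality therefore holds for $v$ and $H_k$, and it passes to the limit.

(c) By \eqref{DA} and the equation, $\partial_\nu\sigma=a\,\Pi D^2v\,\nu-a\tr(\Pi D^2v)\,\nu$. Let $\beta\in C_c^\infty(\R^n)$, vanishing near the origin in case (I). Passing to the limit as before,
\begin{equation}\label{normal}
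\big|\dv\big(\beta(\A(Du))\,\nu\otimes\nu\big)\big|\le c_\beta H .
\end{equation}
For $\HH^{n-2}$-almost every $x\in B$ we have $r^{2-n}\int_{B_r(x)}H^2\to0$ as $r\to0$; see \cite[Section 2.4]{EG}. Let $U$ be a limit of the functions $(u(x+r\,\cdot)-u(x))/r$ at such a point, and evaluate $\Pi$ and $\nu$ at $DU$. We apply (b) to the rows of $\beta\Pi$, and we use \eqref{normal}. This gives
\[
\dv\big(\beta(DU)\Pi\big)=0,\qquad\dv\big(\beta(\A(DU))\,\nu\otimes\nu\big)=0 .
\]
By uniform approximation these identities hold for merely continuous $\beta$. Since $\A$ is a homeomorphism onto its image, we may replace $\beta\circ\A$ by $\beta$ in the second one. Adding them shows that $\beta(DU)$ is constant for every such $\beta$. Hence $U$ is linear, and Corollary \ref{stab} gives $\D u(x)=\{DU\}$.
\end{proof}

\section{Rigidity of entire solutions}\label{rigidity}

In this section we prove the following result.

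\begin{Theorem}\label{liou}
Let $\A$ be of type {\rm(I)} or {\rm(S)}. Every Lipschitz solution for $\A$ in $\R^n\times(-\infty,0)$ is an affine function of $x$ alone.
\end{Theorem}

By Lemma \ref{stationary} we need only consider entire solutions. In case (I) we may then assume $g(1)=1$.

We call $w$ \emph{admissible} if $u=x_n-w$ is an entire solution, $w_n\ge0$, and, in case (I), $|Du|\le1$. An admissible function satisfies
\[
\dv\B(Dw)=0,\qquad\text{where in this section}\quad\B(\zeta):=\A(e)-\A(e-\zeta).
\]
Admissibility is preserved by translations, by the dilations $w(rx)/r$, by the map $w\mapsto-w(-x)$, and by uniformly Lipschitz limits.

We shall use the comparison principle for Lipschitz sub- and supersolutions in bounded domains, which follows from strict monotonicity. Most barriers come from the following observation. Let $v$ be of class $C^2$, with $Dv\ne0$ in case (I), and evaluate $\Pi$ and $\nu$ at $Dv$. Then
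\begin{equation}\label{barrier}
\tr(\Pi D^2v)\ge0\quad\text{and}\quad v_{\nu\nu}\ge0\qquad\Longrightarrow\qquad\dv\A(Dv)\ge0 ,
\end{equation}
and likewise with all signs reversed. This is clear for $\A_k$ by \eqref{DA}, and it passes to the limit.

\subsection{Solutions that are affine in a half-space}

\begin{Proposition}\label{half}
An admissible function that vanishes on $\{x_n\le0\}$ vanishes identically.
\end{Proposition}

\begin{proof}
Let $\mathcal W$ be the set of such functions with Lipschitz constant at most $M$. It is compact, and invariant under dilations and horizontal translations. Put $\beta:=\max_{\mathcal W}w(e)$ and $m:=1-\beta$. For every $w\in\mathcal W$ we then have $w\ge0$ and
\[
W:=\beta x_n-w=u-mx_n\ge0\qquad\text{in }\{x_n\ge0\}.
\]
Suppose that $\beta>0$.

\subsubsection*{Step 1: a flux estimate}
Let $f:=\B_n(Dw)\ge0$. For each $\eps>0$,
\begin{equation}\label{fbounds}
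w_n\le\eps+c_\eps f,\qquad|\B'(Dw)-D'w|\le\eps\sqrt f+c_\eps f ,
\end{equation}
where $\B'$ denotes the first $n-1$ components. The first inequality holds because $f$ vanishes only where $w_n=0$. The second is trivial in case (S). In case (I) its left side is $|g(s)-s||\nu'|$, while $f=1-g(s)\nu_n$. So if $f$ is small, then $s$ and $g(s)$ are close to $1$, and $|\nu'|^2\le2f$.

Let $\Phi(R)$ be the supremum over $\mathcal W$ of the mean value of $f$ on $B'_R\times(0,1)$. By translation invariance $\Phi(2R)\le c\,\Phi(R)$. Let $\eta(x')$ be a cutoff between $B_R'$ and $B'_{2R}$. Since $\B(Dw)=0$ for $x_n<0$, we may test the equation with $\eta(x')(1-x_n)_+$. This gives
\[
\int_{\{0<x_n<1\}}f\eta=\int_{\{0<x_n<1\}}(1-x_n)\big[-w\,\Delta'\eta+(\B'(Dw)-D'w)\cdot D'\eta\big].
\]
We use $w\le\int_0^1w_n\,dx_n$ and \eqref{fbounds} to find
\[
\Phi(R)\le cR^{-2}\big(\eps+c_\eps\Phi(R)\big)+cR^{-1}\big(\eps\sqrt{\Phi(R)}+c_\eps\Phi(R)\big).
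\]
As $\eps$ is arbitrary, it follows that
\begin{equation}\label{flux}
R^2\Phi(R)\to0\qquad\text{as }R\to\infty .
\end{equation}

We can now exclude $m=0$ in case (I). In that case an extremal $w$ would give $u\ge0$ in $\{x_n>0\}$ and $u(e)=0$, while $u\not\equiv0$ there by \eqref{flux}. Choose an annulus in this half-space, centred at some $y$, that contains a zero of $u$ and has $u>0$ on its inner sphere. Consider the radial solution that vanishes on the outer sphere and has $g(|Dv|)=\theta|x-y|^{1-n}$, with $v>0$ in the annulus. For small $\theta>0$ it lies below $u$, a contradiction.

\subsubsection*{Step 2: the size of the bad set}
Let $S\subset\{x_n\ge0\}$ be the closed set of points at which some $\xi\in\D u(x)$ has $\xi_n\le1-\beta/2$. Let $S_\eps$ be the projection of $S\cap\{x_n\le\eps\}$ on $\R^{n-1}$. Integrating vertically, we get
\begin{equation}\label{good}
W(x',x_n)\ge\beta x_n/2\qquad\text{if }x'\notin S_\eps\text{ and }0\le x_n\le\eps .
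\end{equation}
If $x\in S$, then Proposition \ref{dg} with $b=-e$ shows that $|\{w_n>\beta/4\}\cap B_r(x)|\ge\mu r^n$ for every $r$. Hence $\int_{B_r(x)}f\ge r^n/c$. It follows that, for $r\ge\eps$ and $R\ge1$, a $2r$-separated subset of $S_\eps\cap B'_{Rr}(y)$ has at most $cR^{n-1}\Phi(R)$ points. By \eqref{flux} we can fix $R\ge4$ so that this number is at most $\frac12(R/2)^{n-3}$.

If $n\le3$, then $S$ is empty, and \eqref{good} contradicts the definition of $\beta$. Let $n\ge4$. A maximal separated set gives a covering by balls of radius $2r$, and this can be iterated. We obtain $\varsigma\in(0,1]$ such that, for all $y$ and all $\rho\ge\eps$,
\begin{equation}\label{cover}
S_\eps\cap B'_\rho(y)\ \text{ is covered by at most }c\,(\rho/\eps)^{n-3-\varsigma}\text{ balls of radius }\eps .
\end{equation}
Here and in Step 3 the constants are independent of $\eps$ and of $w\in\mathcal W$.

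\subsubsection*{Step 3: a quadratic lower bound}
By \eqref{cover} with $\eps=1$ and a comparison of volumes, there is $y_0$ with $3\le|y_0|\le R_1$ and $\dist(y_0,S_1)>1$, for a fixed $R_1$. Let $R_0:=2(R_1+1)$ and
\[
\varphi(x'):=|x'-y_0|^{-n}-R_0^{-n}.
\]
For $1\le|x'-y_0|\le R_0$ we have $0\le\varphi\le1$ and $\Delta'\varphi\ge1/c$. On $B_1'$ we have $\varphi\ge8\tau_0$, for a fixed $\tau_0>0$.

For small $\eps$, let $\{z_i\}$ be a maximal $\eps$-separated subset of $S_\eps\cap\overline B{}'_{R_0}(y_0)$. Set
\[
P(x'):=\sum_i\Big(\frac{2\eps}{|x'-z_i|}\Big)^{n-3}.
\]
This function is harmonic away from the points $z_i$. Summing \eqref{cover} over dyadic annuli gives
\begin{equation}\label{potential}
P+\eps|DP|+\eps^2|D^2P|\le cN^{-\varsigma}\qquad\text{where }\dist(x',\{z_i\})\ge N\eps,\quad N\ge1 .
\end{equation}
Let $O$ be obtained from $B'_{R_0}(y_0)$ by removing the closures of $B_1'(y_0)$ and of all $B'_{2\eps}(z_i)$. On $O\times(\eps,1)$ consider
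\[
v:=mx_n+\theta\eps^2\big(\varphi(x')-P(x')+x_n^2-2x_n\big).
\]
We have $|\nu'|\le c\theta\eps$: in case (I) because $m\neq0$, and in case (S) because $\nu'=0$. The horizontal second derivatives of $v$ are bounded by $c\theta$. Therefore
\[
v_{\nu\nu}\ge\theta\eps^2(1-c\theta^2),\qquad\tr(\Pi D^2v)\ge\theta\eps^2(1/c-c\theta^2).
\]
We fix $\theta$ so small that \eqref{barrier} makes $v$ a subsolution.

On the top, on the outer lateral boundary, and over the spheres $\partial B'_{2\eps}(z_i)$, we have $v-mx_n\le0\le W$. On the bottom and over $\partial B_1'(y_0)$, \eqref{good} gives $v-mx_n\le\theta\eps^2\le\beta\eps/2\le W$. Thus $v\le u$ in $O\times(\eps,1)$.

Fix $N>2$ so that the right side of \eqref{potential} is at most $2\tau_0$. By \eqref{cover} and a comparison of volumes, for a fixed large $N_1$ there is $y$ with
\[
2\eps\le|y|\le N_1\eps,\qquad\dist(y,\{z_i\})\ge(N+1)\eps .
\]
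For all small $\eps$ we conclude that
\begin{equation}\label{quadratic}
W\ge2\tau_0\theta\eps^2\qquad\text{on }\overline B{}'_\eps(y)\times[\tau_0/2,\,2\tau_0].
\end{equation}

\subsubsection*{Step 4: the contradiction}
By dilation we can choose $w\in\mathcal W$ with $W(\tau_0e)=0$. Let $\psi\in C_c^\infty(\R^{n-1})$ be equal to $|z|^{-n}-(2N_1)^{-n}$ for $1/2\le|z|\le4N_1$. With $y$ from Step 3, put
\[
p(x'):=\theta_1\eps^2\,\psi\Big(\frac{x'-y}\eps\Big),\qquad O_1:=\big\{\eps<|x'-y|<3N_1\eps,\ |x_n-\tau_0|<\tau_0/2\big\}.
\]
Define $F$ on $[-1,1]$ by $F(0)=0$ and $g(F'(\tau))=g(m)-\theta_2\tau$. In case (I) we assume here that $m>0$; if $m<0$, we first reflect in the plane $x_n=\tau_0$. We shall choose $\theta_1$, then $\theta_2$, and finally $\eps$ small. Note that $F(\tau)<m\tau$ for $\tau\ne0$.

In case (S), let $d:=x_n-\tau_0$ and $v:=m\tau_0+F(d)+p$. Then $\dv\A(Dv)\ge\theta_1/c-\theta_2\ge0$ in $O_1$.

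In case (I), let $d$ be the signed distance from the graph $x_n=\tau_0-p(x')/m$, positive above it, and let $v:=m\tau_0+F(d)$. The graph has slope at most $c\theta_1\eps$ and principal curvatures $|\kappa_i|\le c\theta_1$. Hence $d$ is smooth in $O_1$, and
\[
|md-m(x_n-\tau_0)-p|\le c\theta_1^2\eps^2 .
\]
The point of the graph nearest to $x\in O_1$ is at horizontal distance at most $\eps/2$ from $x$. It follows that $\Delta d=\sum_i\kappa_i/(1+\kappa_id)\ge\theta_1/c-c\theta_1^2$. Since $\A(Dv)=(g(m)-\theta_2d)Dd$, we get again
\[
\dv\A(Dv)=-\theta_2+(g(m)-\theta_2d)\Delta d\ge0\qquad\text{in }O_1 .
\]

In both cases
\[
v-mx_n\le p+c\theta_1^2\eps^2+\big(F(d)-md\big).
\]
On the inner lateral boundary the right side is at most $c\theta_1\eps^2\le W$, by \eqref{quadratic}. On the outer one it is negative, since $p\le-\theta_1\eps^2/c$ there. On the top and bottom it is negative for small $\eps$, since $F(d)-md$ stays below a negative constant. Thus $v\le u$ in $O_1$. But $\tau_0e\in O_1$ and $p(0)>0$, so $v(\tau_0e)>m\tau_0=u(\tau_0e)$. This contradiction shows that $\beta=0$.
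\end{proof}

\subsection{Solutions with a one-sided bound}
In case (I) the next lemma is the argument of Crandall and Evans \cite{CE}.

\begin{Lemma}\label{ray}
Let $w$ be admissible. Suppose that it vanishes along a sequence $x^j$ with $(x^j)'$ bounded and $x^j_n\to-\infty$. Then $w\ge\ell(x')$, where $\ell$ is an affine function that vanishes somewhere, and $\ell=0$ in case {\rm(I)}. If instead $x^j_n\to+\infty$, then $w\le\ell(x')$ for such an $\ell$.
\end{Lemma}

\begin{proof}
In case (I), the bound $|Du|\le1$ gives $w(x)\ge x_n-x_n^j-|x-x^j|\to0$. In case (S), the translates $w(\cdot-\tau e)$ decrease as $\tau\to\infty$ and stay locally bounded. Their limit $\ell$ is independent of $x_n$, Lipschitz and harmonic, hence affine. It vanishes at the limit points of $(x^j)'$. The last assertion follows by considering $-w(-x)$.
\end{proof}

\begin{Proposition}\label{onesided}
If $w\ge0$ is admissible and $w(0)=0$, then $w\equiv0$.
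\end{Proposition}

\begin{proof}
Suppose $w\not\equiv0$. By monotonicity $\{w=0\}=\{x_n\le\vartheta(x')\}$ for an upper semicontinuous function $\vartheta$ with values in $[-\infty,\infty]$, and $\vartheta(0)\ge0$. Lemma \ref{ray} shows that $\vartheta$ is locally bounded above, because a nonnegative affine function with a zero vanishes identically. By Proposition \ref{half}, $\vartheta$ is not constant. So $\vartheta(y_1)<\vartheta(y_0)$ for some $y_0,y_1$.

Choose a smooth $\psi$ on $\R_+$ with $\psi(0)=0$ and $\psi'>0$, such that $\psi(|y_0-y_1|)<\vartheta(y_0)-\vartheta(y_1)$. Let it grow so fast that $\vartheta(x')-\psi(|x'-y_1|)\to-\infty$ at infinity. This difference attains its maximum at a point other than $y_1$. Hence the zero set is touched from above by a smooth graph with nonzero slope. There is therefore a closed ball $\overline B_r(z)$ that meets $\{w=0\}$ at a single point $\bar x$ of its boundary, with $\bar x'\ne z'$ and $\bar x_n\ne z_n$.

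Let $h:=\exp(N(r^2-|x-z|^2))-1$. For large $N$, both $\Delta'h$ and $h_{nn}$ are positive on a small closed ball $U$ centred at $\bar x$. By \eqref{barrier}, $x_n-\eps h$ is a supersolution in $U$ for small $\eps>0$. For small $\eps$ we also have $w-\eps h>0$ on $\partial U$. By comparison, $w-\eps h\ge\min_{\partial U}(w-\eps h)>0$ in $U$. This fails at $\bar x$.
\end{proof}

\subsection{The contact set}
For an admissible function $w=x_n-u$ we define the closed set
\[
\Z:=\{x:\ w(x)=0,\ e\in\D u(x)\}.
\]
We first show that a solution can be cut along $\Z$ when this set is large.

\begin{Lemma}\label{cut}
If $\Z$ meets every vertical line, then $\max\{w,0\}$ and $\min\{w,0\}$ are admissible.
\end{Lemma}

\begin{proof}
By Lemma \ref{second}(c), the vertical lines through points where $\D u$ is not a single point cover an $\HH^{n-1}$-null set. Let $x$ be a zero of $w$ on any other vertical line, and let $\bar x=x-\tau e$ be a point of $\Z$ on that line. The function $w(\cdot+\tau e)-w$ has constant sign and vanishes at $\bar x$. Hence $Dw(x)=Dw(\bar x)=0$. We have shown that
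\begin{equation}\label{flatzero}
\D w(x)=\{0\}\qquad\text{for $\HH^{n-1}$-almost every }x\in\{w=0\}.
\end{equation}

Let $T_\lambda:=\min\{w_+/\lambda,1\}$ and $\mu:=\dv\B(Dw_+)$. By the equation,
\[
\mu_\lambda:=\dv\big(T_\lambda\B(Dw)\big)=\frac1\lambda\,\B(Dw)\cdot Dw\;\chi_{\{0<w<\lambda\}}\ge0 ,
\]
and $\mu_\lambda\rightharpoonup\mu$ as $\lambda\to0$. So $\mu$ is a nonnegative measure supported in $\{w=0\}$. As the divergence of a bounded field it satisfies $\mu(B_r)\le cr^{n-1}$, and thus vanishes on $\HH^{n-1}$-null sets. By \eqref{flatzero}, for each $\delta>0$ it is concentrated on an open set in which $|Dw|<\delta$ almost everywhere. For a cutoff $\eta\ge0$ we therefore have
\begin{equation}\label{muest}
\int\eta\,d\mu\le\liminf_{\lambda\to0}\int_{\{|Dw|<\delta\}}\eta\,d\mu_\lambda .
\end{equation}

In case (I) we have $\B(Dw)\cdot Dw=(1-g(s))(1-s)+(g(s)+s)(1-\nu_n)$. In case (S) we have $\B(Dw)\cdot Dw=(g(1)-g(s))w_n+|D'w|^2$. Hence, for small $\delta$,
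\[
\B(Dw)\cdot Dw\le\eps(\delta)\,w_n+2|\Pi Dw|^2\qquad\text{on }\{|Dw|<\delta\},
\]
where $\eps(\delta)\to0$ as $\delta\to0$. Integrating along vertical lines, we see that the first term contributes at most $c\,\eps(\delta)$ to \eqref{muest}.

For the second term let $0<\delta'<\delta$. Take a smooth $\zeta$ with values in $[0,1]$, supported in $[\delta'/2,2\delta]$, equal to one on $[\delta',\delta]$, and with $|\zeta'(\tau)|\le c/\tau$. The field $\Xi(\xi):=\zeta(|\xi-e|)\,\Pi(\xi)(e-\xi)$ satisfies $|\Xi|\le2\delta$ and $|D\Xi|\le c$. Moreover $\Xi(Du)\cdot Dw=\zeta(|Dw|)|\Pi Dw|^2$. By Lemma \ref{second}(b),
\[
\frac1\lambda\int_{\{0<w<\lambda\}}\eta\,\Xi(Du)\cdot Dw=-\int T_\lambda\dv\big(\eta\,\Xi(Du)\big)\le c\delta+c\int_{\{0<|Dw|\le2\delta\}}\eta H .
\]
We let $\delta'\to0$, then $\lambda\to0$, and then $\delta\to0$. This gives $\mu=0$. Since $\B(Dw)=\B(Dw_+)+\B(D\min\{w,0\})$, both assertions follow.
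\end{proof}

The next lemma takes the place of the strong maximum principle for the gradient. We denote by $\K(u)$ the closed convex hull of the essential range of $Du$.

\begin{Lemma}\label{spread}
Let $w=x_n-u$ be admissible, with $0\in\Z$, and let $e$ be an extreme point of $\K(u)$. Suppose that there is a quadratic polynomial $\varphi$ with $D^2\varphi=2I$, $\varphi(e)=0$ and
\begin{equation}\label{face}
\varphi(\zeta)\le-\tfrac12|\zeta-e|^2\qquad\text{for all }\zeta\in\K(u)\text{ with }\zeta_n=1 .
\end{equation}
Then either $\Z$ meets every vertical line, or it contains a sequence $x^j$ with $(x^j)'$ bounded and $|x_n^j|\to\infty$.
\end{Lemma}

\begin{proof}
Suppose that neither holds, and let the vertical line over $y\neq0$ miss $\Z$. We can choose $\rho<|y|$ small and $l$ large so that the top, the bottom and the inner lateral boundary of
\[
O:=\{\rho<|x'-y|<2|y|,\ |x_n|<l\}\ni0
\]
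form a compact set $E$ disjoint from $\Z$. Let $v=u_k$ be given by Lemma \ref{second}(a) in a ball containing $\overline O$. By Corollary \ref{stab}, $\dist(Dv,\K(u))\to0$ uniformly on $\overline O$. Furthermore, there is $\tau>0$ such that for large $k$
\begin{equation}\label{away}
|v-x_n|+|Dv-e|\ge\tau\qquad\text{on }E .
\end{equation}
Indeed, at $x\in E$ either $w(x)\ne0$ or $e\notin\D u(x)$. In the latter case $e\notin\conv\D u(x)$, because $e$ is extreme. Corollary \ref{stab} then keeps $Dv$ away from $e$ near $x$.

Let $\LL:=\dv(D\A_k(Dv)D\,\cdot)$ and define
\[
Y:=v-x\cdot Dv,\qquad X:=\begin{cases}v_nx'-x_nD'v&\text{in case (I)},\\ x'&\text{in case (S)}.\end{cases}
\]
Invariance under translations and dilations gives $\LL v_i=\LL Y=0$. We also have $\LL X=0$: in case (I) by invariance under rotations, and in case (S) directly.

Let $h\in C_c^\infty(\R^{n-1})$ coincide, near $\{\rho\le|z-y|\le2|y|\}$, with the multiple of $|z-y|^{-n}-(3|y|/2)^{-n}$ for which $h(0)=4$. Then $\Delta' h>0$ near this annulus, and $h<0$ near its outer boundary. Consider
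\[
\Psi:=h(X)-NY^2+N^2\varphi(Dv)+N'(v_n-1).
\]
Recall that $\zeta_n\le1$ on $\K(u)$. Given $N$, by \eqref{face} and compactness we can choose $N'$ so that
\[
N^2\varphi(\zeta)+N'(\zeta_n-1)\le2-\tfrac12N^2|\zeta-e|^2\qquad\text{in a neighbourhood of }\K(u).
\]
Since $0\in\Z$, there are points $x^k\to0$ with $Du_k(x^k)\to e$, and at these points $\Psi\to4$. So for large $k$ the maximum of $\Psi$ over $\overline O$ exceeds $3$. At a maximum point we then have $h(X)>1$ and $NY^2+N^2|Dv-e|^2\le c$. Consequently
\[
|Dv-e|+|v-x_n|+|X-x'|\le cN^{-1/2}.
\]
Here and below $c$ is independent of $N$ and $k$. For large $N$ the maximum point is not on $E$, by \eqref{away}. It is not on the outer lateral boundary either, because $h(X)>1$. Hence it is an interior point, and $\LL\Psi\le0$ there.

On the other hand, write $[\xi,\zeta]:=\langle D\A_k(Dv)\xi,\zeta\rangle$ and let $\mathcal Q$ be as in \eqref{Q}. Then
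\[
\LL\Psi=\sum_{i,j<n}h_{ij}(X)\,[DX_i,DX_j]-2N[DY,DY]+2N^2\mathcal Q .
\]
Since $DY=-\sum_ix_iDv_i$, we have $[DY,DY]\le c\mathcal Q$. We decompose $DX_i=p_i+r_i$, where
\[
p_i=v_ne_i-v_ie,\quad r_i=x_iDv_n-x_nDv_i\quad\text{in case (I)},\qquad p_i=e_i,\quad r_i=0\quad\text{in case (S)}.
\]
Then $[r_i,r_i]\le c\mathcal Q$. The vectors $p_i$ are orthogonal to $\nu$, so $g'$ does not enter $[p_i,p_j]=a\,p_i\cdot p_j$. At the maximum point this matrix is as close to the identity as we wish, for large $N$ and $k$. The Cauchy--Schwarz and Young inequalities now give
\[
\LL\Psi\ge1/c+(2N^2-cN-c)\,\mathcal Q>0
\]
for large $N$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
Let $u$ be an entire solution. Let $U$ be a \emph{blow-down}, that is, a limit of $u(R_jx)/R_j$ with $R_j\to\infty$. Then $DU\in\K(u)$ almost everywhere. If $V$ is a closed convex neighbourhood of $\conv\D U(0)$, then $DU\in V$ near the origin, and Corollary \ref{stab} gives $\K(u)\subset V$. Hence
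\begin{equation}\label{blowdown}
\K(u)=\K(U)=\conv\D U(0).
\end{equation}
In particular $u$ is affine if $U$ is. Replacing $u$ by $U$, we may assume that $u(0)=0$ and that $\D u(0)$ contains every extreme point of $\K(u)$. We may also assume $\K(u)\ne\{0\}$.

In case (I), take a point of $\K(u)$ of maximal length. After a rotation and a rescaling of $u$ and $g$, this point is $e$ and $g(1)=1$. Then \eqref{face} holds trivially with $\varphi(\zeta)=|\zeta-e|^2$.

In case (S), consider the face of $\K(u)$ on which the last coordinate is maximal, and take a point of maximal length in it. We subtract a linear function from $u$ and translate $g$ so that this point becomes $e$. Then $e$ is a farthest point of the face from some $\zeta_0$. So it is an extreme point of $\K(u)$, and \eqref{face} holds with
\[
\varphi(\zeta):=|\zeta-\zeta_0|^2-|e-\zeta_0|^2+(\zeta-e)\cdot(e-\zeta_0).
\]

In both cases Lemma \ref{spread} applies to $w=x_n-u$. If $\Z$ meets every vertical line, then $w_+$ and $(-w(-x))_+$ are admissible by Lemma \ref{cut}. Both vanish by Proposition \ref{onesided}, so $w\equiv0$.

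Otherwise, after replacing $w$ by $-w(-x)$ if necessary, Lemma \ref{ray} gives $w\ge\ell(x')$. The function $w-\ell$ is admissible and nonnegative. Its blow-downs vanish by Proposition \ref{onesided}. By \eqref{blowdown}, $w-\ell$ is affine.
\end{proof}

\section{Conclusion}

We now return to the notation of Paragraph \ref{geometry}.

\begin{Lemma}\label{decay}
Assume \eqref{qs}. For every $\delta>0$ there is $\rho=\rho(n,K,\delta)\in(0,1/2)$ with the following property. If $w$ is a Lipschitz solution for $\B_{\xi,h}$ in $Q_1$ with $|Dw|\le1$, then $\osc_{Q_\rho}Dw\le\delta$.
\end{Lemma}

\begin{proof}
Otherwise there are such fields $\B_j$, solutions $w_j$ and radii $\rho_j\to0$ with $\osc_{Q_{\rho_j}}Dw_j>\delta$. We rescale parabolically so that $Q_{2\rho_j}$ becomes $Q_1$. By Lemmas \ref{family} and \ref{basic}(b), after rotations and the subtraction of constants, a subsequence converges to a Lipschitz solution $w$ in $\R^n\times(-\infty,0)$. The limit field is either the restriction of a field of type (S), or is related to a field of type (I) by \eqref{change}. By Theorem \ref{liou}, $Dw$ is constant. By Corollary \ref{stab}, the rescaled gradients converge to this constant uniformly in $Q_{1/2}$, a contradiction.
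\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We replace $u$ by $u(x_0+rx,t_0+r^2\lambda t/g(\lambda))/(\lambda r)$ and $g$ by $g(\lambda\,\cdot)/g(\lambda)$. We may thus assume $r=\lambda=g(1)=1$ and $(x_0,t_0)=(0,0)$. Proposition \ref{gradbound} gives $|Du|\le h_0$ in $Q_{1/2}$, with $h_0=h_0(n,K)\ge1$. This is the first estimate in \eqref{mainest}.

Let $c_1$ be the constant of Lemma \ref{family}(c), and let $\rho$ be given by Lemma \ref{decay} for $\delta=1/c_1$. Set $h_j:=2^{-j}h_0$ and $r_j:=\frac12(\rho/c_1)^j$. We construct points $\xi_j$ with $|\xi_j|\le h_0$ such that
\begin{equation}\label{iteration}
Du\in\xi_j+\Lambda_j\overline B_1\quad\text{almost everywhere in}\quad C_j:=\Big\{|\Lambda_jx|<r_j,\ -\frac{r_j^2}{h_j\Gamma_j}<t<0\Big\}\subset Q_{1/2},
\end{equation}
where $\Lambda_j$ and $\Gamma_j$ correspond to $(\xi_j,h_j)$. For $j=0$ we take $\xi_0=0$.

Assume \eqref{iteration} for some $j$. The change of variables \eqref{change} produces a solution $w$ for $\B_{\xi_j,h_j}$ in $Q_1$ with $|Dw|\le1$. Choose $\zeta$ in the essential range of $Dw$ on $Q_\rho$, and set $\xi_{j+1}:=\xi_j+\Lambda_j\zeta$. Then $|\xi_{j+1}|\le h_0$. Since the matrices are symmetric,
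\[
\|\Lambda_j\Lambda_{j+1}^{-1}\|=\|\Lambda_{j+1}^{-1}\Lambda_j\|\le c_1 .
\]
Together with $h_j\Gamma_j\le c_1^2h_{j+1}\Gamma_{j+1}$, this shows that $C_{j+1}$ lies in the part of $C_j$ that corresponds to $Q_\rho$. There, by Lemma \ref{decay},
\[
|\Lambda_{j+1}^{-1}(Du-\xi_{j+1})|\le c_1|Dw-\zeta|\le1 .
\]
This proves \eqref{iteration} for $j+1$.

We have $\Theta_j^2\le h_j(|\xi_j|+h_j)$, hence $\|\Lambda_j\|\le c\,2^{-j/2}$. Also $h_j\Gamma_j\le c$. Therefore $C_j\supset Q_{r_j/c}$ and
\[
\osc_{Q_{r_j/c}}Du\le c\,2^{-j/2}\qquad\text{for all }j .
\]
This is the second estimate in \eqref{mainest}, with $\alpha=\log\sqrt2/\log(c_1/\rho)$.

Finally, let $N>0$ bound the oscillation of $u$ near a compact subset of $\Omega_T$, and take $r=N/\lambda$. The cylinder $Q_r^\lambda$ has depth $N^2/(\lambda g(\lambda))$. For one large $\lambda$, estimate \eqref{mainest} therefore applies at every point of the compact set. Hence $Du$ is locally H\"older continuous.
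\end{proof}

\subsection{Continuity under the weaker assumption}
It remains to prove Theorem \ref{cont}. Its second assertion is contained in Theorem \ref{liou}. For the first, fix $M$ and repeat the proof of Lemma \ref{decay} with the single field $\A$, which by \eqref{mono} is of class $(M,L,\varpi)$ for suitable $L$ and $\varpi$. For every $\delta>0$ we obtain $\rho=\rho(n,g,M,\delta)>0$ such that
\[
\sup_{Q_r}|Du|\le M\quad\Longrightarrow\quad\osc_{Q_{\rho r}}Du\le\delta
\]
for every solution and every standard cylinder in its domain. Thus $Du$ has a continuous representative. \qed

\end{document}
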